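\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\newcommand{\pu}{{\rm PU}}
\newcommand{\su}{{\rm SU}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\eps}{\varepsilon}

\title[New non-arithmetic lattices]{New non-arithmetic lattices in $\pu(2,1)$ and $\pu(3,1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct complex hyperbolic lattices from the cohomology of rank two
unitary local systems on punctured spheres. This raises the number of known
non-arithmetic commensurability classes from 23 to 24 in $\pu(2,1)$, and from
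2 to 4 in $\pu(3,1)$.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we construct three non-arithmetic lattices acting on the complex
ball $\B^n$, one for $n=2$ and two for $n=3$, and we show that their
commensurability classes are new. Commensurability is always understood up to
conjugation by an isometry of the ball.

The first non-arithmetic lattices in $\pu(2,1)$ are due to
Mostow~\cite{mostow}. The hypergeometric construction of Deligne and
Mostow~\cite{DM} accounts for nine classes. Deraux, Parker and
Paupert~\cite{DPP1,DPP} reached 22 by building fundamental domains for triangle
groups. In $\pu(3,1)$ two classes were known, one from~\cite{DM} and one found
by Deraux~\cite{deraux3} among the lattices of Couwenberg, Heckman and
Looijenga~\cite{CHL}. Both have adjoint trace field $\Q(\sqrt3)$. Recently
Yu~\cite{yu} showed that a mirror stabilizer in Deraux's lattice gives a 23rd
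class in $\pu(2,1)$, again with adjoint trace field $\Q(\sqrt3)$.

Our groups $\Lambda$, $\Gamma_{4,4}$ and $\Gamma_{3,6}$ are defined in
section~\ref{sec:construction}.

\begin{thm}\label{thm:two}
The group $\Lambda$ is a non-cocompact, non-arithmetic lattice in $\pu(2,1)$,
with adjoint trace field $\Q(\sqrt6)$ and orbifold Euler characteristic $5/6$.
It lies in none of the 22 classes of~\cite{DPP}, and it is not commensurable to
the lattice of~\cite{yu}.
\end{thm}

\begin{thm}\label{thm:three}
The groups $\Gamma_{4,4}$ and $\Gamma_{3,6}$ are non-cocompact, non-arithmetic
lattices in $\pu(3,1)$. The adjoint trace field of the first is $\Q(\sqrt2)$,
and that of the second contains $\sqrt6$. They are commensurable neither to
each other nor to the non-arithmetic lattices of~\cite{DM} and~\cite{deraux3}.
\end{thm}

Together with the earlier examples, these give the following count.

\begin{thm}\label{thm:count}
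There are at least 24 commensurability classes of non-arithmetic lattices in
$\pu(2,1)$, and at least 4 in $\pu(3,1)$.
\end{thm}

We do not decide whether there are infinitely many classes, and we obtain no
example with $n\geq4$.

The construction follows the plan of~\cite{DM}, with local systems of rank two
in place of rank one. To get an algebraic moduli space, the local system must
have a finite orbit under the mapping class group. The two orbits we use are
known: they correspond to algebraic solutions of the sixth Painlev\'e equation,
see~\cite{boalch2,LT}. Taking cohomology with a moving scalar puncture is
Katz's middle convolution~\cite{katz}, whose relation to Painlev\'e VI and to
complex reflections is developed in~\cite{boalch1,DR}. What we prove here is
that the resulting monodromy groups are lattices, and that they are new.

Discreteness comes from a criterion that only involves general points of
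boundary divisors (section~\ref{sec:criterion}). It is an algebro-geometric
form of a principle used by Thurston~\cite{thurston} and in~\cite{CHL}. Its
hypotheses are checked by hand in section~\ref{sec:results}. Trace fields
(section~\ref{sec:invariants}) then separate our groups from all known classes,
except that $\Lambda$ has the same field as the sporadic groups
$\Sp(3,\sigma_1)$ and $\Sp(6,\sigma_1)$ of~\cite{DPP}. These two are treated in
section~\ref{sec:relations}.

Throughout, $\e(t)=e^{2\pi it}$. We view $\B^n$ as the set of positive lines in
a Hermitian space of signature $(1,n)$. A \emph{vertical translation} is a
unitary map $z\mapsto z+it\langle z,v\rangle v$ with $v\neq0$ isotropic and
$t\in\R^*$.

\section{Cohomology of unitary local systems}

\subsection{Weights and holomorphic forms}

Let $S\subset\PP^1$ be finite, and let $W$ be a unitary local system of rank
$r$ on $\PP^1\setminus S$. The \emph{weights} of $W$ at $P\in S$ are the
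numbers $\mu_1,\dots,\mu_r\in[0,1)$ such that the monodromy around $P$ has
eigenvalues $\e(\mu_j)$. We write $|W|$ for the sum of all the weights at all
points, and $\nu(W)$ for the number of non-zero weights.

Let $H(W)$ be the image of $H^1_c(\PP^1\setminus S,W)$ in
$H^1(\PP^1\setminus S,W)$. It is the quotient of $H^1_c$ by the radical of the
Hermitian form $i\int u\wedge\bar v$. Let $\Omega(W)$ be the space of square
integrable holomorphic 1-forms with values in $W$. In a coordinate $z$ centered
at $P$, these have the shape
\begin{equation}\label{eq:local}
 \omega=\sum_j z^{-\mu_j}f_j(z)\,e_j\,dz,
\end{equation}
where the $f_j$ are holomorphic at $0$ and the $e_j$ are orthonormal flat
eigensections. By~\cite{zucker},
$H(W)=\Omega(W)\oplus\overline{\Omega(\overline W)}$, and the form is positive
definite on the first summand and negative definite on the second.

The forms~\eqref{eq:local} are the sections of a vector bundle of degree
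$|W|-2r$. Its $H^1$ is dual to the space of bounded holomorphic sections of
$\overline W$, and these are flat by the maximum principle. So if $W$ has no
non-zero flat section,
\begin{equation}\label{eq:dim}
 \dim\Omega(W)=|W|-r,\qquad \dim H(W)=\nu(W)-2r.
\end{equation}
If $W$ is trivial, both spaces vanish.

\begin{lem}\label{lem:growth}
Let $\omega$ be a holomorphic $W$-valued 1-form. Suppose that
$|\omega/dz|=O(|z|^{-\kappa_P})$ near each point $P$ of a finite set containing
$S$, where $\kappa_P\in\R$ and $\sum\kappa_P<2$. Then $\omega=0$.
\end{lem}

\begin{proof}
We may assume that $\infty$ is not in the set. Then
$\log|\omega/dz|+\sum\kappa_P\log|z-P|$ is subharmonic on $\C$ and tends to
$-\infty$ at infinity.
\end{proof}

\subsection{Pinching a curve}

A simple closed curve $c$ cuts $\PP^1\setminus S$ into two \emph{sides}. Each
is a punctured sphere with one new puncture, the \emph{node}. Choose orthogonal
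decompositions of the restrictions of $W$ to the sides, and call the summands
\emph{pieces}. A piece $U$ is \emph{dominant} if $\Omega(U)\neq0$. Let
$A_U\subset H(W)$ be the image of the compactly supported cohomology of $U$,
and let $T$ be the Dehn twist about $c$.

\begin{lem}\label{lem:pinch}
Suppose that $H(W)$ has signature $(1,n)$, and that the monodromy of $W$ along
$c$ has finite order $k$.
\begin{enumerate}
\item $T^k$ acts on $H(W)$ trivially or as a vertical translation.
\item There is at most one dominant piece. If there is one, then $H(W)$ is the
orthogonal direct sum of the spaces $A_U$, each $A_U$ is isomorphic to $H(U)$,
and $T^k$ acts trivially.
\item Consider configurations tending to a stable curve in which only $c$ is
pinched, with bounded twisting about $c$. Let $\omega_l$ be holomorphic forms
of norm one on them, whose classes converge to $v\in H(W)$. Then there is a
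dominant piece $U$, we have $v\in A_U$, and a subsequence of the
$U$-components of the $\omega_l$ converges locally uniformly to a non-zero
element of $\Omega(U)$.
\end{enumerate}
\end{lem}

\begin{proof}
The $A_U$ are mutually orthogonal. Let $I$ be the orthogonal complement of
their sum. A class in $I$ restricts to zero on both sides. By Mayer--Vietoris
it is represented by $d\phi\otimes e$, with $\phi$ a real cut-off function
across $c$ and $e$ a flat section near $c$. Thus $I$ is isotropic. We lift
$T^k$ to $W$ by the identity away from $c$. It then fixes $I^\perp$ pointwise,
which proves (1).

If $U$ is dominant, $A_U$ contains a positive vector. Then $I=0$, the space
$A_U$ is non-degenerate, and the other $A_{U'}$ are negative definite.
Extension by zero preserves the Hermitian forms, so (2) follows.

In (3), Montel's theorem gives a subsequence converging on compact subsets of
each side to a square integrable holomorphic form. If the component of the
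limit in a piece $U'$ is zero, then $v\perp A_{U'}$. This cannot hold for all
pieces, because $v$ is not isotropic. Now apply (2).
\end{proof}

We will also use the following remark. Suppose that the monodromy along $c$ is
a scalar $\lambda_U$ on each piece $U$ of one side. Then $T$ itself lifts to
$W$. With a suitable orientation convention, it acts by $\lambda_U$ on these
spaces $A_U$, and trivially on those coming from the other side.

\section{Description of the construction}\label{sec:construction}

\subsection{Two finite orbits}

Put
$$
 (b_1,b_2,b_3,b_4)=\left(\tfrac13,\tfrac13,\tfrac12,\tfrac14\right)
 \text{ if }n=2,\qquad
 (b_1,b_2,b_3,b_4)=\left(\tfrac38,\tfrac38,\tfrac38,\tfrac38\right)
 \text{ if }n=3.
$$
Consider quadruples in $\su(2)$ with $\tr A_j=2\cos\pi b_j$ and
$A_1A_2A_3A_4=-1$. They are irreducible, since no sum $\sum\pm b_j$ is an odd
integer. Such a quadruple is determined up to conjugacy by
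$$
 (u_1,u_2,u_3)=(\tr A_2A_3,\ \tr A_1A_3,\ \tr A_1A_2),
$$
and Fricke's relation reads
\begin{align*}
 u_1^2+u_2^2+u_3^2+u_1u_2u_3&=u_3-\sqrt2\,(u_1+u_2) &&(n=2),\\
 u_1^2+u_2^2+u_3^2+u_1u_2u_3&=2 &&(n=3).
\end{align*}
Exchanging the two roots of this equation in one of the variables gives three
involutions. The pure mapping class group of the four-punctured sphere acts by
the words of even length in them, see for instance~\cite{CL}. One checks
directly that each of the following sets $\mathcal O$ is a single orbit.

\begin{itemize}
\item For $n=2$, the eight points
\begin{gather*}
 (0,0,0),\quad(-\sqrt2,0,0),\quad(0,-\sqrt2,0),\quad(-\sqrt2,-\sqrt2,0),\\
 (0,0,1),\quad(-\sqrt2,0,1),\quad(0,-\sqrt2,1),\quad(-\sqrt2,-\sqrt2,-1).
\end{gather*}
\item For $n=3$, the sixteen solutions with coordinates in $\{0,\pm1\}$. Twelve
have exactly one zero coordinate, and four have $u_1u_2u_3=-1$.
\end{itemize}

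Both orbits are realized in $\su(2)$. For $n=2$, the point $(0,0,0)$ is given
by the unit quaternions
\begin{equation}\label{eq:quaternions}
 A_1=\tfrac12(1+\mathbf i+\mathbf j+\mathbf k),\quad
 A_2=\tfrac12(1+\mathbf i+\mathbf j-\mathbf k),\quad
 A_3=\tfrac1{\sqrt2}(\mathbf j-\mathbf i).
\end{equation}
For $n=3$, take $A_j=\cos\frac{3\pi}8+\mathbf n_j\sin\frac{3\pi}8$, where
$\mathbf n_1,\mathbf n_2,\mathbf n_3$ are pure unit quaternions with mutual
inner products $(4-\sqrt2)/(2+\sqrt2)$. Then all $u_j$ equal $-1$. By Fricke's
relation one of $A_1A_2A_3$, $A_3A_2A_1$ has trace $-2\cos\frac{3\pi}8$, and we
number the $A_j$ accordingly.

When $b_1=b_2$, the half twist $(A_1,A_2)\mapsto(A_1A_2A_1^{-1},A_1)$ acts by
one of the involutions, followed by the exchange of $u_1$ and $u_2$. For $n=3$,
the cyclic shift of the $A_j$ acts by an involution, a permutation and two sign
changes. So $\mathcal O$ is invariant under all mapping classes that permute
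the punctures by an element of $G$, where $G=\langle(12)\rangle$ for $n=2$ and
$G=S_4$ for $n=3$.

For a curve surrounding the punctures $i$ and $j$, write the corresponding
trace as $2\cos\pi\sigma$ with $0<\sigma<1$. Table~\ref{tab:sigma} counts the
points of $\mathcal O$ according to $\sigma$.

\begin{table}[htbp]
\begin{tabular}{|c|c|cccc|c|}\hline
$n$ & $\{i,j\}$ & $\sigma=1/3$ & $1/2$ & $2/3$ & $3/4$ & mean of $1-\sigma$\\\hline
2 & $\{1,2\}$ & 3 & 4 & 1 & 0 & $13/24$\\
2 & $\{1,3\}$, $\{2,3\}$ & 0 & 4 & 0 & 4 & $3/8$\\
3 & any & 6 & 4 & 6 & 0 & $1/2$\\\hline
\end{tabular}
\medskip
\caption{Traces along the two orbits.}\label{tab:sigma}
\end{table}

\subsection{The groups}

Let $S=\{t_1,\dots,t_{n+1},x,y\}$, and fix standard loops around these points
with trivial product. To a point of $\mathcal O$ we attach the rank two unitary
local system $W$ with monodromy $g_j=\e(b_j/2)A_j$ around $t_j$, and scalar
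monodromy $\e(\mu)$ around $x$. Here $\mu=1/3$ for $n=2$. For $n=3$ we take
$\mu=5/8-1/p$, where $(p,q)=(4,4)$ or $(3,6)$.

The monodromy around $y$ is then $\e(7/12)A_4$ for $n=2$. For $n=3$ it is the
scalar $\e(5/8-1/q)$, because $1/p+1/q=1/2$. The weights at $t_j$ are $b_j$ and
$0$, and the others are listed in Table~\ref{tab:weights}.

\begin{table}[htbp]
\begin{tabular}{|c|c|c|c|c|}\hline
Group & $n$ & $b_1,\dots,b_{n+1}$ & weights at $x$ & weights at $y$\\\hline
$\Lambda$ & 2 & $1/3,\ 1/3,\ 1/2$ & $1/3,\ 1/3$ & $17/24,\ 11/24$\\
$\Gamma_{4,4}$ & 3 & $3/8,\ 3/8,\ 3/8,\ 3/8$ & $3/8,\ 3/8$ & $3/8,\ 3/8$\\
$\Gamma_{3,6}$ & 3 & $3/8,\ 3/8,\ 3/8,\ 3/8$ & $7/24,\ 7/24$ & $11/24,\ 11/24$\\\hline
\end{tabular}
\medskip
\caption{The three families of local systems.}\label{tab:weights}
\end{table}

In each case $|W|=3$ and $\nu(W)=n+5$. By~\eqref{eq:dim}, $H(W)$ has signature
$(1,n)$, and $\Omega(W)$ is a positive line in it.

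The pairs $(S,W)$ form a connected covering $M'$ of $M_{0,n+3}$, of degree
$N=8$ or $16$. Let $X'$ be the normalization of $\overline M_{0,n+3}$ in $M'$.
Put $X=X'/G$, let $D\subset X$ be the boundary divisor, and let $M$ be the
smooth locus of $X\setminus D$. A M\"obius map of finite order fixing $x$ and
$y$ is a rotation, so $G$ acts freely on $M'$ outside codimension two.

Since $W$ is irreducible, its automorphisms are scalar. Hence the spaces
$\PP H(W)$ form a flat bundle over $M$, with monodromy
$\rho:\pi_1(M)\to\pu(n,1)$. We define $\Lambda$, $\Gamma_{4,4}$ and
$\Gamma_{3,6}$ to be the image of $\rho$ in the three cases. The line
$\Omega(W)$ gives a $\rho$-equivariant holomorphic \emph{period map}
$f:\widetilde M\to\B^n$.

\subsection{The period map}\label{sec:period}

Let $\omega$ span $\Omega(W)$, and let $\kappa_P$ now denote the larger weight
at $P$. Then
\begin{equation}\label{eq:delta}
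 \sum_{P\in S}\kappa_P=2+\delta,\qquad
 \delta=\tfrac5{24}\ \ (n=2),\qquad \delta=\tfrac14\ \ (n=3).
\end{equation}
Whenever the two weights at a point are distinct, they differ by more than
$\delta$. By Lemma~\ref{lem:growth}, at such a point the coefficient of
$z^{-\kappa_P}$ in~\eqref{eq:local} is non-zero. We call it the \emph{leading
coefficient}. For the same reason, $f_1$ and $f_2$ have no common zero at any
point of $\PP^1$.

\begin{prop}\label{prop:torelli}
The period map is a local biholomorphism.
\end{prop}

\begin{proof}
If $S$ is deformed by a Beltrami differential $\beta$, the derivative of the
class of $\omega$ pairs with $\eta\in\Omega(\overline W)$ to give
$\int\beta\,(\omega,\eta)$, up to a constant. Here $(\omega,\eta)$ is the
quadratic differential given by the pairing of $W$ with $\overline W$. So the
codifferential of $f$ is the map
$$
 \Omega(\overline W)\to H^0(\PP^1,K^2(S)),\qquad \eta\mapsto(\omega,\eta),
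$$
between two spaces of dimension $n$. The forms~\eqref{eq:local} for
$\overline W$ make up a rank two bundle of degree $n-2$. By the non-vanishing
statements above, pairing with $\omega$ maps this bundle onto $K^2(S)$, which
has degree $n-1$. The kernel has degree $-1$, so it has no sections.
\end{proof}

\section{A uniformization criterion}\label{sec:criterion}

In this section $X$ is any normal projective variety of dimension $n=2$ or $3$,
with a reduced divisor $D$. We assume that $X$ is covered by \emph{charts}.
These are quotient maps of polydiscs by finite groups, unramified in
codimension one away from $D$, under which $D$ pulls back to a union of
coordinate hyperplanes. This holds for the pairs of
section~\ref{sec:construction}, because the boundary of $\overline M_{0,n+3}$
has normal crossings.

Let $M$ be the smooth locus of $X\setminus D$. Let $f:\widetilde M\to\B^n$ be a
local biholomorphism, equivariant for a representation with image
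$\Gamma\subset\pu(n,1)$.

Suppose that the monodromy around a component $D_j$ has finite order $m_j$, and
that $D_j$ is given by $z_1=0$ near a general point. Then $f$ is a bounded
single-valued function of $(z_1^{1/m_j},z_2,\dots,z_n)$. It therefore extends
holomorphically, with values in $\B^n$ by the maximum principle. We call $D_j$
\emph{regular} if the extension is a local biholomorphism, and
\emph{contracted} if its restriction to $z_1=0$ has rank less than $n-1$. Let
$D_\infty$ be the union of the components with monodromy of infinite order.

\begin{prop}\label{prop:criterion}
Assume the following.
\begin{enumerate}
\item[(a)] The monodromy around each component of $D_\infty$ has a power which
is a vertical translation, and $D_\infty$ pulls back to at most one hyperplane
in each chart.
\item[(b)] Every other component of $D$ is regular or contracted.
\end{enumerate}
Then $\Gamma$ is a lattice, and $f$ identifies $M$ with the complement of an
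analytic subset of $\Gamma\backslash\B^n$. The quotient $\Gamma\backslash\B^n$
is the complement of a finite set in a projective variety, and it is compact if
and only if $D_\infty$ is empty.
\end{prop}

We use three results from birational geometry.
\begin{enumerate}
\item[(F1)] The log canonical ring of a projective log canonical pair of
dimension at most three is finitely generated. This follows from the log
minimal model program and log abundance~\cite{KMM}.
\item[(F2)] If $P$ is nef and big, $E$ is effective and $P^{n-1}\cdot E=0$,
then $P$ and $P+E$ have the same section ring~\cite[Theorem~B]{FKL}. If this
ring is finitely generated, $P$ is semiample~\cite[Theorem~2.3.15]{laz}.
\item[(F3)] A Kawamata log terminal (klt) point has arbitrarily small
neighborhoods whose smooth locus has finite fundamental group~\cite{braun}.
\end{enumerate}

\begin{proof}
\emph{Step 1: the canonical class.} This step uses only (a), until its last
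sentence. Put
$$
 \Delta=D_\infty+\sum\left(1-\frac1{m_j}\right)D_j.
$$
The charts show that $(X,\Delta)$ is log canonical, and klt away from
$D_\infty$. After extracting roots of the coordinates, we may assume that in
each chart the monodromy around a hyperplane is trivial or a vertical
translation. Then $f$ is holomorphic in the charts that miss $D_\infty$.

Near a component of $D_\infty$, use Siegel coordinates
$\{(w,u):\operatorname{Im}w>|u|^2\}$ on $\B^n$, in which a fixed power of the
monodromy around that component is $w\mapsto w+1$. They are well defined up to
the centralizer of this translation. The centralizer preserves
$\psi=\operatorname{Im}w-|u|^2$, and it multiplies
$dw\wedge du_1\wedge\dots\wedge du_{n-1}$ by constants of modulus one.

Take a chart in which $D_\infty$ is $z_1=0$, with monodromy $w\mapsto w\pm a$,
$a>0$. Then $\e(w/a)$ is single-valued, bounded, and non-zero for $z_1\neq0$.
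Hence $w$ is a positive multiple of $\frac1{2\pi i}\log z_1$ plus a holomorphic
function. Since $|u|^2<\operatorname{Im}w$, the map $u$ is holomorphic too.
Thus $dw\wedge du_1\wedge\dots\wedge du_{n-1}$ has at most a logarithmic pole,
and $\psi$ is a positive multiple of $-\log|z_1|$ plus a smooth function.

The zeros of the Jacobian of $f$ therefore define an effective $\Q$-divisor
$E$, supported on $D_\infty$ and the non-regular components, such that
\begin{equation}\label{eq:L}
 (n+1)L:=K_X+\Delta-E
\end{equation}
extends $f^*K_{\B^n}$. The induced metric on $L$ is smooth in the charts away
from $D_\infty$, and its curvature is a positive multiple of the pull-back of
the K\"ahler form. Near $D_\infty$, local generators of $L$ have squared norm
$\psi$, and their transition functions are constants of modulus one.

So $L$ is numerically trivial on $D_\infty$. The metric is good in Mumford's
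sense, so on other subvarieties the degree of $L$ is the integral of the top
power of the curvature~\cite[Theorem~1.4]{mumford}. In particular $L$ is nef
and big, and $M$ has finite volume. A curve not contained in $D_\infty$ has
$L$-degree zero only if $f$ is constant on it, and then it meets neither $M$
nor $D_\infty$. Finally, (b) gives $L^{n-1}\cdot E=0$.

\emph{Step 2: contraction.} By (F1) and (F2), $L$ is the pull-back of an ample
$\Q$-divisor under a birational morphism $g:X\to\widehat X$ onto a normal
variety. By Step~1, $g$ is an isomorphism on $M$. It contracts all components
of $D$ except the regular ones, the set $g(D_\infty)$ is finite, and its
preimage is $D_\infty$. Since $E$ is exceptional,
$g^*(K_{\widehat X}+g_*\Delta)=K_X+\Delta-E$. Hence $(\widehat X,g_*\Delta)$ is
klt on $X^\circ=\widehat X\setminus g(D_\infty)$.

\emph{Step 3: smoothness.} Let $\Gamma_0\subset\Gamma$ be a torsion-free normal
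subgroup of finite index, and let $Z\to X^\circ$ be the corresponding finite
normal cover. It ramifies to order exactly $m_j$ along a regular component
$D_j$. So $Z$ is klt, and $f$ defines a complex hyperbolic structure on $Z$
outside codimension two.

By (F3), the holonomy near a point of $Z$ is finite, hence trivial. So $f$ is
single-valued there, and it extends by normality. The vector fields
$\partial_1,\dots,\partial_n$ dual to the coordinates $f_1,\dots,f_n$ of $f$
also extend by normality. They stay independent, as
$\partial_if_j=\delta_{ij}$. Their flows preserve the singular locus, which has
dimension less than $n$ and must therefore be empty. Thus $Z$ is smooth, and
$f$ is a local biholomorphism everywhere.

\emph{Step 4: completeness.} Suppose a path of finite length leaves every
compact subset of $Z$. We may perturb it to lie over $M$. Its image in $X$ then
approaches a single component of $D_\infty$, so $\psi\to\infty$ along it. This
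is impossible, because $\log\psi$ is a Busemann function and hence Lipschitz.
So $Z$ is complete of finite volume. We conclude that
$Z=\Gamma_0\backslash\B^n$ and $X^\circ=\Gamma\backslash\B^n$.
\end{proof}

For $n=2$, the Gauss--Bonnet formula and the identity $c_1^2=3c_2$ of Chern
forms give
\begin{equation}\label{eq:chi}
 \chi^{orb}(\Gamma\backslash\B^2)=3L^2.
\end{equation}

\section{Results}\label{sec:results}

We return to the three families of section~\ref{sec:construction}. Each
component of $D$ is obtained by pinching a curve $c$. By
Tables~\ref{tab:sigma} and~\ref{tab:weights}, the monodromy of $W$ along $c$
has finite order. Lemma~\ref{lem:pinch} then gives the following alternative.
\begin{itemize}
\item If there is no dominant piece, the component lies in $D_\infty$, and a
power of its monodromy is a vertical translation.
\item If $U$ is dominant, the monodromy has finite order and $f$ maps the
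component into $\PP A_U$. In particular it is contracted if $\dim H(U)<n$.
\end{itemize}

\subsection{Collisions of two points}\label{sec:pairs}

Put $o=y$ if $n=2$ and $o=t_4$ if $n=3$, and place $o$ at infinity. The
positions $z_P$ of the other $n+2$ points, taken modulo translation, fill out
the complement $\mathcal C$ of the hyperplanes $z_P=z_Q$ in $\C^{n+1}$.

Normalize $\omega$ so that its leading coefficient at $o$, in the coordinate
$1/z$, equals $1$. Its class is a multivalued holomorphic map $\Phi$ from an
$N$-sheeted cover of $\mathcal C$ to $H(W)\cong\C^{n+1}$, with monodromy in
${\rm U}(1,n)$. It is homogeneous of degree $-h$, where $h=1-\kappa_o$ equals
$7/24$ for $n=2$ and $5/8$ for $n=3$. By Proposition~\ref{prop:torelli}, its
Jacobian determinant $J$ has no zeros.

Let $c$ surround two points $P,Q\neq o$. Let $U$ be the restriction of $W$ to
the outer side, the one containing $o$. Table~\ref{tab:pairs} gives the weights
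of $U$ at the node, and defines a number $\theta$. These weights are at most
$\kappa_P+\kappa_Q$, and their sum is the sum of the weights at $P$ and $Q$.
Hence $|U|=3$, and $U$ is dominant.

\begin{table}[htbp]
\begin{tabular}{|l|c|c|}\hline
$\{P,Q\}$ & weights at the node & $\theta$\\\hline
$\{x,t_i\}$ & $\mu+b_i,\ \mu$ & $1-\mu-b_i$\\
$\{t_i,t_j\}$ & $(b_i+b_j\pm\sigma)/2$ & $1-\sigma$\\
$\{y,t_i\}$, $n=3$ & $1-1/q,\ 5/8-1/q$ & $1/q$\\
$\{x,y\}$, $n=3$ & $3/4,\ 3/4$ & $1/4$\\\hline
\end{tabular}
\medskip
\caption{Collisions of two points. In the first row, $\theta=1/3,1/3,1/6$ for
$n=2$, and $\theta=1/p$ for $n=3$.}\label{tab:pairs}
\end{table}

As coordinates on $\mathcal C$ we take $\eps=z_P-z_Q$ and the positions of the
other points relative to $(z_P+z_Q)/2$.

\begin{prop}\label{prop:pairs}
Near a point of the hyperplane $\eps=0$ lying on no other hyperplane, each
branch of $\Phi$ is a holomorphic function of $s=\eps^\theta$ and the other
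coordinates. If $\{P,Q\}\neq\{x,y\}$, it is a local biholomorphism in these
variables.
\end{prop}

\begin{proof}
We first show that $2/\theta$ half twists about $c$ preserve $W$ and act
trivially on $H(W)$, when lifted by the identity on the outer side. This says
that $\Phi$ is single-valued in $s$. By Lemma~\ref{lem:pinch}(2), we need only
look at the inner side.

For $\{x,t_i\}$, the inner side splits into rank one pieces with weights
$(\mu,b_i,\theta)$ and $(\mu,0,1-\mu)$. Their cohomology has dimension $1$ and
$0$, so $T$ is a complex reflection of order $1/\theta$. The pair $\{y,t_i\}$
is similar. For $\{x,y\}$, the monodromy along $c$ has order $4$.

For $\{t_i,t_j\}$ with $\sigma<b_i+b_j$, the inner side has four non-zero
weights and no flat section, so its cohomology vanishes. It remains to see that
$W$ is preserved. If $\sigma=1/2$, $2/3$ or $3/4$, this holds because
$(A_iA_j)^{1/\theta}=\pm1$. If $\sigma=1/3$, then $b_i=b_j$ and $\tr A_iA_j=1$.
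This implies $A_iA_jA_i=A_jA_iA_j$, so three half twists fix the pair
$(A_i,A_j)$. The only other case is $\sigma=b_1+b_2=2/3$ with $n=2$, where the
monodromy along $c$ has order $3=1/\theta$.

Next we show that $\Phi$ is bounded. As $f$ extends across $s=0$, it suffices
to bound $\|\omega\|$. If $\|\omega\|\to\infty$ along a sequence,
Lemma~\ref{lem:pinch}(3) applied to $\omega/\|\omega\|$ gives a non-zero
element of $\Omega(U)$ whose leading coefficient at $o$ vanishes. Its weights
at the node are at most $\kappa_P+\kappa_Q$, so this
contradicts~\eqref{eq:delta} and Lemma~\ref{lem:growth}. Hence $\Phi$ is
holomorphic in $s$.

It follows that $J=O(|\eps|^{\theta'-1})$ with $\theta'=\theta$. For $\{x,y\}$
we can take $\theta'=2\theta=1/2$. Indeed, $\Phi$ then maps the
three-dimensional locus $s=0$ into the two-dimensional space $A_U$, so its
Jacobian in the new variables is divisible by $s$.

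Let $\theta_{PQ}$ be the mean of $\theta'$ over the $N$ sheets, and consider
$$
 F=\frac1N\sum_{\rm sheets}\log|J|+\sum_{\{P,Q\}}(1-\theta_{PQ})\log|z_P-z_Q|.
$$
This function is pluriharmonic on $\mathcal C$, and locally bounded above
outside a subset of codimension two of $\C^{n+1}$. It therefore extends to a
plurisubharmonic function. Now $J$ is homogeneous of degree $-(n+1)(h+1)$,
while Tables~\ref{tab:sigma} and~\ref{tab:pairs} give
$$
 \sum(1-\theta_{PQ})=
 \begin{cases}
 6-\left(\frac13+\frac13+\frac16+\frac{13}{24}+\frac38+\frac38\right)
   =\frac{31}8=3(h+1) & (n=2),\\[4pt]
 10-\left(\frac3p+\frac3q+\frac32+\frac12\right)=\frac{13}2=4(h+1) & (n=3).
 \end{cases}
$$
So $F$ descends to $\PP^n$, and it is constant. The upper bounds for $|J|$ on
the various sheets must then all be sharp, that is,
$|J|\asymp|\eps|^{\theta'-1}$. This proves the second claim.
\end{proof}

The variable $s$ is a root of a local equation of $D$ in $X$. When $2/\theta$
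is odd, this uses the fact that the transposition of $t_i$ and $t_j$ belongs to
$G$. Since $\Phi$ is homogeneous of non-zero degree,
Proposition~\ref{prop:pairs} shows that the components in the first three rows
of Table~\ref{tab:pairs} are regular. Those in the last row are contracted.

\subsection{The three-dimensional groups}

\begin{prop}\label{prop:lattice3}
The groups $\Gamma_{4,4}$ and $\Gamma_{3,6}$ are lattices.
\end{prop}

\begin{proof}
Modulo $G=S_4$, section~\ref{sec:pairs} covers all collisions of two points.
Every other curve $c$ has three points of $S$ on each side. The corresponding
divisors of $\overline M_{0,6}$ are pairwise disjoint, which gives hypothesis
(a) of Proposition~\ref{prop:criterion}.

Decompose the two sides of such a curve into irreducible pieces. A piece of
rank one has $\nu\leq4$. A side containing both $x$ and $y$ has abelian
monodromy, so a piece of rank two has $\nu\leq6$. By~\eqref{eq:dim},
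$\dim H(U)\leq2$ for every piece. Hence these components are contracted or lie
in $D_\infty$, and (b) holds.
\end{proof}

\subsection{The two-dimensional group}\label{sec:surface}

\begin{prop}\label{prop:lattice2}
The group $\Lambda$ is a lattice, with orbifold Euler characteristic $5/6$.
\end{prop}

\begin{proof}
The remaining curves $c$ separate $y$ and one other point from the rest. The
four corresponding divisors of $\overline M_{0,5}$ are disjoint, so (a) holds.

By~\eqref{eq:dim}, a piece with $\dim H(U)\geq2$ can only be the whole
restriction of $W$ to a side containing $x,t_i,t_j$. Its weights at the node
are the fractional parts of $2/3-(b_i+b_j\pm\sigma)/2$. So $|U|=2$ unless
$b_i+b_j+\sigma>4/3$. By Table~\ref{tab:sigma}, $U$ is dominant exactly when
the pair is $\{t_i,t_3\}$ and $\sigma=3/4$. For each of $i=1,2$, the four
points of $\mathcal O$ in question form one cycle under $T$. We get two curves
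in $X'$, exchanged by $G$. We must show that their image $C\subset X$ is
regular.

The covering $M'$ is pulled back by the map
$\overline M_{0,5}\to\overline M_{0,4}$ that forgets $x$. Near $C$, the surface
$X$ is thus obtained from this fibration by a base change of order $4$. The
fiber is $C\cup C'$, where $C'$ corresponds to $t_i=t_3$, and $X$ has an $A_3$
singularity at $C\cap C'$. Hence $C^2=-1/4$. The monodromy around $C'$ is
trivial. The other components of $D$ that meet $C$ are $x=t_i$ and $x=t_3$.
They cross it transversally, and their monodromies have orders $3$ and $6$.

The monodromy of $W$ along $c$ has eigenvalues $\e(1/8)$ and $\e(3/8)$, and a
loop around $C$ corresponds to $T^4$. So the order $m$ of the monodromy around
$C$ divides $2$. Write $1-k/m$ for the coefficient of $C$ in $\Delta-E$, where
$k\geq1$ is an integer. Adjunction and~\eqref{eq:L} give
\begin{equation}\label{eq:LC}
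 3L\cdot C=\left(1-\frac13-\frac16-\frac14\right)-\frac km\,C^2
 =\frac14+\frac k{4m}.
\end{equation}
In particular $C$ is not contracted.

Take charts $(s,w)$ along $C=\{s=0\}$, ramified over each component of $D$ to
the order of its monodromy. The Jacobian of $f$ is $s^{k-1}$ times a unit,
since the other three components are regular. As $f(C)$ lies in a complex
geodesic, we can write $f=(f_1,s^lf_2)$ with $l\geq1$ and $f_2$ not divisible
by $s$. The Jacobian is then $\pm l s^{l-1}(f_2\,\partial_wf_1+O(s))$. So $l=k$
and $\partial_wf_1$ has no zero on $C$. Thus $f$ makes $C$ into a hyperbolic
orbifold of type $(3,4,6)$, and $2L\cdot C=1/4$. By~\eqref{eq:LC}, $k/m=1/2$.
Hence $k=1$, the curve $C$ is regular, and $\Lambda$ is a lattice.

We compute $L^2$ on $X'$. Let $\ell$ be the pull-back of a line under the map
$X'\to\overline M_{0,5}\to\PP^2$ given by the coordinates on $\mathcal C$, so
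that $\ell^2=8$. By Proposition~\ref{prop:pairs}, $\Phi$ is a nowhere vanishing
section of $L-h\ell$ away from the exceptional curves of this map, well defined
up to constants of modulus one. So $L-h\ell$ is numerically a combination of
the exceptional curves. These are pairwise disjoint, and $L$ has degree zero on
all of them except the two above $C$. Therefore
$$
 L^2=8\left(\frac7{24}\right)^2+2\,\frac{(1/8)^2}{-1/4}=\frac59
 \quad\text{on }X'.
$$
Dividing by $|G|=2$ and using~\eqref{eq:chi}, we get $\chi^{orb}=5/6$.
\end{proof}

\section{Commensurability invariants}\label{sec:invariants}

\subsection{Cusps}

\begin{prop}\label{prop:cusps}
None of the three lattices is cocompact.
\end{prop}

\begin{proof}
Take a curve around $x,t_i,t_j$ such that $\mu+(b_i+b_j+\sigma)/2=1$. For
$\Lambda$ we use $\{i,j\}=\{1,3\}$ and $\sigma=1/2$. For $\Gamma_{4,4}$ we use
$\sigma=1/2$, and for $\Gamma_{3,6}$ we use $\sigma=2/3$. On each side the
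weights add up to $2$ and there is no flat section. So there is no dominant
piece, and $D_\infty$ is not empty.
\end{proof}

\subsection{Adjoint trace fields}

The adjoint trace field of a lattice is generated by the numbers
$\tr{\rm Ad}\,\gamma=|\tr\gamma|^2-1$, computed with unitary lifts. It is a
commensurability invariant~\cite[\S12]{DM}. If $W$ is defined over a field $K$,
then so are $H(W)$ and $\rho$, and the adjoint trace field lies in $K\cap\R$.

\begin{prop}\label{prop:fields}
The adjoint trace fields of $\Lambda$ and $\Gamma_{4,4}$ are $\Q(\sqrt6)$ and
$\Q(\sqrt2)$. That of $\Gamma_{3,6}$ contains $\sqrt6$.
\end{prop}

\begin{proof}
For $\Lambda$, equation~\eqref{eq:quaternions} shows that the monodromy of $W$
lies in the Hamilton quaternions over $K=\Q(\sqrt{-2},\sqrt{-3})$. This algebra
is split, so $W$ is defined over $K$, and $K\cap\R=\Q(\sqrt6)$. The inside of a
curve around $x,y$ splits into pieces with weights
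$(\frac13,\frac{17}{24},\frac{23}{24})$ and
$(\frac13,\frac{11}{24},\frac5{24})$, the first of which is dominant. The twist
$T$ therefore has eigenvalues $\e(1/24)$, $\e(19/24)$ and $1$, so
$|\tr T|^2=3+\sqrt6$.

For $\Gamma_{p,q}$, let $T_1$ be the twist about a curve around $x,y,t_1$. The
inside splits into two rank one pieces, with weights $7/8$ and $1/4$ at the
node. The first piece $U$ is dominant with $\dim H(U)=2$, and the second has
one-dimensional cohomology. So $T_1$ has eigenvalues $\e(1/8)$, $\e(1/8)$,
$\e(3/4)$ and $1$. The twist $T_2$ about a smaller curve around $x,t_1$ is a
complex reflection, acting by $\e(-1/p)$ on a line of $A_U$. Hence
$$
 |\tr T_1T_2|^2=\left|1+\e(-1/p)-i\sqrt2\right|^2=
 \begin{cases}4+2\sqrt2&(p=4),\\ 3+\sqrt6&(p=3).\end{cases}
$$

Finally, for $\Gamma_{4,4}$, the scalar $\e(\mu)$ and the traces and
determinants of $g_i$, $g_ig_j$ and $g_1g_2g_3$ lie in $K=\Q(\e(1/8))$. So the
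monodromy of $W$ spans a quaternion algebra over $K$. It is split, because
$g_1-1$ is a zero divisor. Thus $W$ is defined over $K$, and
$K\cap\R=\Q(\sqrt2)$.
\end{proof}

A non-cocompact arithmetic lattice in $\pu(n,1)$ has adjoint trace field $\Q$.
Indeed, its non-trivial Galois conjugates would lie in compact groups, and
these contain no non-trivial unipotent elements. So our three lattices are
non-arithmetic. The two earlier classes in $\pu(3,1)$ have adjoint trace field
$\Q(\sqrt3)$, see~\cite{deraux3}. This completes the proof of
Theorem~\ref{thm:three}.

\section{Commensurability relations}\label{sec:relations}

Among the 23 earlier classes in $\pu(2,1)$, only those of $\Sp(3,\sigma_1)$ and
$\Sp(6,\sigma_1)$ have adjoint trace field $\Q(\sqrt6)$, see
\cite[Appendix~A.11]{DPP} and~\cite[Theorem~1.1]{yu}. The next two propositions
therefore finish the proof of Theorems~\ref{thm:two} and~\ref{thm:count}.

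\subsection{The Galois conjugate period map}

Characteristic classes of Galois conjugate representations were used to
distinguish Deligne--Mostow lattices in~\cite{KM,mcmullen}. We use a
qualitative version of that idea.

\begin{prop}
The groups $\Lambda$ and $\Sp(3,\sigma_1)$ are not commensurable.
\end{prop}

\begin{proof}
Let $\varphi$ be the automorphism of $K=\Q(\sqrt{-2},\sqrt{-3})$ induced by
$\e(1/24)\mapsto\e(7/24)$. The local system $W^\varphi$ has finite monodromy,
so it is unitary. Its weights are those of $W$, except at $y$ where they are
$23/24$ and $5/24$. Thus $H(W^\varphi)$ has signature $(1,2)$. Its period map
is bounded, so it extends to a holomorphic map $F:\B^2\to\B^2$ with
$F\circ\gamma=\gamma^\varphi\circ F$ for $\gamma\in\Lambda$. This map is not
constant, since $\Lambda^\varphi$ contains non-trivial unipotent elements.

The curve $C$ of section~\ref{sec:surface} gives a compact curve in
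$\Lambda\backslash\B^2$. For $W^\varphi$, the side containing $x,t_i,t_3$ has
weights $1/8$ and $3/8$ at the node. Its total weight is $2$, so it is not
dominant. The other side has one-dimensional cohomology. By
Lemma~\ref{lem:pinch}, $F$ is constant on each lift of $C$.

Suppose that a conjugate $\Sigma$ of $\Sp(3,\sigma_1)$ shares a subgroup
$\Gamma_0$ of finite index with $\Lambda$. We may take $\Gamma_0$ torsion-free
and normal in $\Sigma$. Then $\Sigma$ normalizes a Zariski dense subgroup of
${\rm PGL}_3(K)$, so it lies in ${\rm PGL}_3(K)$, and
$\gamma\mapsto\gamma^\varphi$ extends to a homomorphism $\Sigma\to\pu(2,1)$.
Let $\alpha$ be the K\"ahler form of the ball. It follows that the class of
$F^*\alpha$ in $H^2(\Gamma_0\backslash\B^2,\R)$ comes from
$H^2(\Sigma,\R)=H^2(\Sigma\backslash\B^2,\R)$.

By Deraux~\cite[\S1]{derauxab}, $\Sigma\backslash\B^2$ is the complement of a
point in the quotient of an Abelian surface by a finite group, whose linear
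part is the reflection group $G_{12}$. This group is irreducible and has
non-trivial determinant, so $H^2(\Sigma\backslash\B^2,\R)$ is one-dimensional.
Hence $[F^*\alpha]=\lambda[\alpha]$ for some real $\lambda$. Integrating over a
compact curve above $C$ gives $\lambda=0$. But a general hyperplane section of
$\widehat X$ gives a compact curve on which $F$ is not constant, so
$\lambda>0$. This is a contradiction.
\end{proof}

\subsection{Cusp volumes}

For $\Sp(6,\sigma_1)$ we adapt the method of~\cite[\S7.2.2]{DPP} to a group
with two cusps. Here we follow the sign convention of that paper, so polar
vectors of mirrors are positive.

Two complex reflections of angle $\pi/3$ with braid length $3$ have unit polar
vectors $r,a$ with $\langle a,r\rangle=1$. They generate a parabolic group
$\Pi_v$ fixing the null vector $v=a-r$. The cube of their product is
$T_v:z\mapsto z+i\sqrt3\langle z,v\rangle v$. Suppose that $\Pi_v$ and
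$\Pi_{v'}$ are two such groups, and that disjoint horoballs at $v$ and $v'$
have quotients of volumes $V$ and $V'$. Then
\begin{equation}\label{eq:horoballs}
 4\sqrt{VV'}\leq|\langle v,v'\rangle|^2 .
\end{equation}
Indeed, for tangent horoballs with $V=V'$, Lemma~7.11 and the proof of
Proposition~7.12 in~\cite{DPP} give
$V=(3-\tr T_vT_{v'})/12=|\langle v,v'\rangle|^2/4$. Moving the point of
tangency does not change $VV'$.

\begin{prop}
The groups $\Lambda$ and $\Sp(6,\sigma_1)$ are not commensurable.
\end{prop}

\begin{proof}
We use the following data on $\Sigma=\Sp(6,\sigma_1)$
from~\cite[\S3.1 and Appendix~A.1]{DPP}. Its orbifold Euler characteristic is
$43/72$. The unit polar vectors of its standard reflections $R_1,R_2,R_3$ have
Gram determinant $-\beta$, where $\beta=3+\sqrt6$. The pair $R_2,R_3$ has braid
length $6$. The reflections
$$
 A=R_2R_3R_2R_3^{-1}R_2^{-1},\qquad B=R_3^{-1}R_2^{-1}R_3R_2R_3
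$$
both have braid length $3$ with $R_1$. There are exactly two cusps, represented
by the null vectors $v$ and $v'$ of the pairs $(R_1,A)$ and $(R_1,B)$.

Put $R=R_2R_3R_2^{-1}$, with unit polar vector $r$. Iterating the move
$(Y,Z)\mapsto(YZY^{-1},Y)$ takes $(R_2,R_3)$ to $(R,R_2)$, then to $(A,R)$,
then to $(B,A)$. These moves do not change the Gram determinant of the three
polar vectors. Since $v$ and $v'$ are null and orthogonal to the polar vector
of $R_1$, expanding the determinants for $(R_1,A,R)$ and $(R_1,B,A)$ gives
$$
 |\langle v,r\rangle|^2=|\langle v,v'\rangle|^2=\beta,
 \qquad\text{hence}\qquad |\langle v,Rv\rangle|^2=\beta^2<30.
$$

Suppose that the two groups are commensurable. By Margulis' commensurator
theorem (see~\cite[\S6.3]{DPP}), after conjugation they lie in a common lattice
$\Gamma$. Let $d=[\Gamma:\Sigma]$. Comparing Euler characteristics gives
$43\,[\Gamma:\Lambda]=60\,d$, so $d\geq43$.

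By~\cite[Theorem~4.1]{parker}, each cusp of $\Gamma$ has a precisely invariant
horoball whose quotient has volume at least $1/4$. If $v$ and $v'$ are
inequivalent under $\Gamma$, the stabilizer of $v$ in $\Sigma$ has index $d$ in
its stabilizer in $\Gamma$. Applying~\eqref{eq:horoballs} to $v$ and $Rv$ gives
$d\leq\beta^2<30$. If they are equivalent, then $d=d_1+d_2$, where $d_1,d_2$
are the indices of the stabilizers at $v$ and $v'$.
Applying~\eqref{eq:horoballs} to $v$ and $v'$ gives $d_1d_2\leq\beta^2<30$, so
$d\leq30$. Both cases contradict $d\geq43$.
\end{proof}

\end{document}
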